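\documentclass[reqno,12pt]{amsart}
\usepackage[letterpaper,hmargin=1in,vmargin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\newcommand\Oh{\mathcal{O}}
\newcommand\D{\partial}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\Var{Var}

\newtheorem{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\title{Spectral uniqueness of anisotropic harmonic oscillators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every harmonic oscillator in the plane is determined among all smooth potentials by the spectrum of its semiclassical Schr\"odinger operator. The same holds in higher dimensions if the frequencies are within a factor of two of one another, and for arbitrary frequencies under a bound on the gradient of the unknown potential. In the plane we also show that a smooth potential isospectral to an elliptic polynomial is itself a polynomial, and that the isospectral set of an elliptic symbol is precompact. The proofs combine dilations with a priori estimates obtained from the heat trace.
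\end{abstract}
\maketitle

\section{Introduction}

We consider the problem of recovering a potential in the class
\begin{equation}\label{e:class}
\{V\in C^\infty(\R^n;\R): \inf V>-\infty\},\qquad n\ge2,
\end{equation}
from the spectrum of $P=-h^2\Delta+V$. We call $V$ and $V_0$ \emph{isospectral} if, for some $h_0>0$ and all $h\in(0,h_0]$, the two operators have the same spectrum with multiplicities. The lower bound in \eqref{e:class} is no restriction here: it follows from a lower bound on the spectrum of any selfadjoint realization as $h\to0$ (see \cite[\S3]{dhv}).

Datchev, Hezari and Ventura \cite{dhv} proved that radial monotonic potentials, and in particular $|x|^2$, are spectrally determined in this class. They are the analogues of balls in Kac's problem. We treat the analogues of ellipsoids.

\begin{thm}\label{t:osc}
Let $V_0=\sum_{j=1}^n\omega_j^2x_j^2$, where $0<\omega_1\le\dots\le\omega_n$, and let $V$ in the class \eqref{e:class} be isospectral to $V_0$. Suppose that at least one of the following holds:
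\begin{enumerate}
\item[(a)] $n=2$;
\item[(b)] $\omega_n\le2\omega_1$;
\item[(c)] there are $C$ and $\gamma<1$ such that
\begin{equation}\label{e:grad}
|\nabla V|\le C(1+|V|)^\gamma .
\end{equation}
\end{enumerate}
Then $V=V_0\circ T$ for a Euclidean isometry $T$.
\end{thm}

Thus in the plane there is no hypothesis on the frequencies, and none on the symmetry, analyticity or growth of $V$. Cases (a) and (c) come from two more general results. Write $\langle x\rangle=(1+|x|^2)^{1/2}$, and call $V_0$ an \emph{elliptic symbol of order $d$} if $|\D^\beta V_0|\le C_\beta\langle x\rangle^{d-|\beta|}$ for all $\beta$ and $V_0\ge c|x|^d-C$ for some $c>0$. A polynomial is elliptic if its top degree part is positive away from $0$.

\begin{thm}\label{t:reg}
Let $n=2$, and let $V_0$ be an elliptic symbol of order $d\ge2$ with $\min V_0=0$. Every $V$ in the class \eqref{e:class} which is isospectral to $V_0$ tends to infinity at infinity, has minimum $0$, and satisfies
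\begin{equation}\label{e:symbol}
|\D^\beta V|\le C_\beta(1+V)^{1-|\beta|/d}\qquad\text{for all }\beta,
\end{equation}
where $C_\beta$ depends only on $V_0$ and $\beta$. In particular these potentials, translated so that $V(0)=0$, form a relatively compact subset of $C^\infty(\R^2)$.
\end{thm}

The next result needs only finitely many trace invariants. Let $E_0(h)\le E_1(h)\le\cdots$ be the min-max values of $P$, and $E^0_j(h)$ those of $-h^2\Delta+V_0$. We say that the spectra \emph{agree up to $o(h^N)$} if, for each $\lambda$,
\[
\sup\{|E_j(h)-E_j^0(h)|: E_j^0(h)\le\lambda\}=o(h^N),\qquad h\to0.
\]

\begin{thm}\label{t:poly}
Let $V_0$ be an elliptic polynomial of degree $d\ge2$ on $\R^n$. Let $V$ in the class \eqref{e:class} satisfy \eqref{e:grad} with $1-1/d\le\gamma<1$, and let $k$ be an integer with $2k(1-\gamma)>2+n/d$. If the spectra agree up to $o(h^{2k})$, then $V$ is a polynomial of degree $d$.
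\end{thm}

For a planar elliptic polynomial, the inverse problem among all smooth potentials therefore reduces to a finite dimensional one. We solve it for a family which includes double wells such as $|x|^4-x_1^2$.

\begin{cor}
Let $n=2$, and let $V$ in the class \eqref{e:class} be isospectral to an elliptic polynomial $V_0$. Then $V$ is a polynomial of the same degree. If $V_0=|x|^4+Q(x)$ for a real quadratic form $Q$, then $V=V_0\circ T$ for a Euclidean isometry $T$.
\end{cor}

We have not been able to remove \eqref{e:grad} when $n\ge3$ and $\omega_n>2\omega_1$. We also use more data than \cite{dhv}, where the spectrum is needed only up to $o(h^2)$ and in a bounded interval. One value of $h$ would not suffice: McKean and Trubowitz \cite{mt} found an infinite dimensional family of potentials $q$ on $\R$ with the spectrum of $x^2$ at $h=1$, and one can take $V=q(x_1)+\omega_2^2x_2^2$.

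For domains, the passage from balls to ellipses is known only in part. Hezari and Zelditch \cite{hz} proved that ellipses of small eccentricity are determined by their spectrum among all smooth domains. See \cite{dh} for a survey of the earlier work.

For semiclassical Schr\"odinger operators in one dimension, uniqueness results are due to Colin de Verdi\`ere and Guillemin \cite{cg}, Colin de Verdi\`ere \cite{c}, and Guillemin and Wang \cite{gw}. Guillemin and Hezari \cite{gh} and West \cite{west} study nonisometric potentials whose spectra agree up to $\Oh(h^\infty)$. In higher dimensions, Guillemin and Uribe \cite{gu} determine analytic wells with rationally independent frequencies among potentials which are even in every variable. This covers nonresonant oscillators within that class. The symmetry assumption is weakened by Hezari \cite{h}, and in the plane by Wang \cite{wang} and Wei \cite{wei}; Wei needs one reflection symmetry and a generic condition. These results recover the Taylor series at the minimum, so they determine the potential only under an analyticity assumption. We know of no earlier explicit nonradial potential in dimension $n\ge2$ which is determined among all smooth potentials.

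Ellipsoids are not extremal for the isoperimetric inequality, and we replace that inequality by a Liouville argument. Isospectrality is preserved when both potentials are dilated, so an a priori estimate applied to large dilates of $V$ forces its high derivatives to vanish. Estimating Sobolev norms by heat invariants and interpolation is familiar from the compactness theorems of Br\"uning \cite{br}, Donnelly \cite{do}, and Osgood, Phillips and Sarnak \cite{ops}. Smith and Zworski \cite{sz} showed that the heat trace detects the regularity of a bounded, compactly supported potential.

The main difficulty here is that $V$ is unbounded and could have arbitrarily tall and narrow peaks at high energy, and then the nonlinear terms of the invariants cannot be controlled by interpolation. In the plane we exclude such peaks by using the heat trace at all length scales, with an absorption argument in the spirit of Widman's hole filling \cite{wi}. Case (b) of Theorem \ref{t:osc} has a short independent proof, which uses the trial functions of Payne, P\'olya and Weinberger \cite{ppw} and the uncertainty principle.

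\section{Review of trace formulas}

Let $b=(b_u)_{0\le u\le1}$ be the standard Brownian bridge in $\R^n$. Thus $b_0=b_1=0$, all moments of $\|b\|_\infty$ are finite, and $b_u-b_v$ is a centered Gaussian with covariance $D(u,v)\,\mathrm{Id}$, where
\[
D(u,v)=|u-v|(1-|u-v|),\qquad \iint_{[0,1]^2}D\,du\,dv=\frac16 .
\]
For $\tau\ge0$ put
\[
\overline V_\tau(x)=\int_0^1V(x+\sqrt\tau\,b_u)\,du,\qquad M_\tau(F;V)=\int_{\R^n}\E\,F(\overline V_\tau(x))\,dx .
\]
Let $e_t(s)=e^{-ts}$. For $V$ in the class \eqref{e:class}, the Feynman--Kac formula \cite{si} gives the following identity in $(0,\infty]$:
\begin{equation}\label{e:fk}
\Tr e^{-tP}=(4\pi th^2)^{-n/2}M_{2th^2}(e_t;V).
\end{equation}

\begin{lem}\label{l:law}
If $V$ is isospectral to an elliptic symbol $V_0$, then $M_\tau(F;V)=M_\tau(F;V_0)$ for all $\tau\ge0$ and all Borel $F\ge0$. In particular the spectra agree for every $h>0$, the sublevel sets of $V$ and $V_0$ have the same volumes, and $\inf V=\inf V_0$.
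\end{lem}

\begin{proof}
Fix $\tau>0$. The functional $F\mapsto M_\tau(F;V)$ is a measure on a half line. By \eqref{e:fk}, its Laplace transform is finite and equal to that for $V_0$ when $t\ge\tau/(2h_0^2)$. Hence the two measures coincide. Jensen's inequality gives $M_\tau(e_t)\le M_0(e_t)$, and Fatou's lemma then gives $M_0(e_t)=\lim_{\tau\to0}M_\tau(e_t)$. So the measures also coincide at $\tau=0$.
\end{proof}

Suppose now that $V\to\infty$ at infinity and that $F$ is smooth and vanishes for large $s$. The \emph{trace invariants} are the formal Taylor coefficients of $M_\tau$:
\[
a_k(F;V)=\frac1{(2k)!}\int_{\R^n}\E\left[\D_\sigma^{2k}\Big|_{\sigma=0}F\Big(\int_0^1V(x+\sigma b_u)\,du\Big)\right]dx .
\]
Odd derivatives in $\sigma$ have mean zero. We have $a_0(F;V)=\int F(V)\,dx$, and for $\Lambda,R>0$,
\begin{equation}\label{e:scale}
a_k\big(F;\Lambda^{-1}V(R\,\cdot)\big)=R^{2k-n}a_k\big(F(\cdot/\Lambda);V\big).
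\end{equation}
We write $|\nabla^kV|^2=\sum_{i_1,\dots,i_k}(\D_{i_1}\cdots\D_{i_k}V)^2$.

\begin{lem}\label{l:form}
For $k\ge1$,
\begin{equation}\label{e:form}
a_k(F;V)=c_k\int F''(V)|\nabla^kV|^2dx+\sum_{j=3}^{2k}\int F^{(j)}(V)\,Q_{k,j}\,dx,
\end{equation}
where $c_k\ne0$, and $Q_{k,j}$ is a universal linear combination of products $\D^{\beta_1}V\cdots\D^{\beta_j}V$ with $1\le|\beta_i|\le k$ and $\sum_i|\beta_i|=2k$.
\end{lem}

\begin{proof}
By the chain rule, $a_k$ is a combination of integrals of $F^{(j)}(V)\,\D^{\beta_1}V\cdots\D^{\beta_j}V$ with $|\beta_i|\ge1$ and $\sum|\beta_i|=2k$. If one factor has order greater than $k$, integrate by parts until its order is $k$. This preserves the form of the terms and leaves every factor with order at most $k$. Now $j\ge2$, and the terms with $j=2$ have $|\beta_1|=|\beta_2|=k$. The identity
\[
\int F''(V)(\D_if\,\D_lg-\D_lf\,\D_ig)\,dx=-\int F'''(V)f\,(\D_iV\,\D_lg-\D_lV\,\D_ig)\,dx
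\]
shows that such a term depends only on $\beta_1+\beta_2$, modulo admissible terms with $j=3$.

To identify the sum of these terms, note that the same manipulations apply to $V\in C_0^\infty$ and $F(s)=s^2/2$. In that case
\[
M_\tau(F;V)=\frac1{2(2\pi)^n}\iint\!\int|\widehat V(\xi)|^2e^{-\tau|\xi|^2D(u,v)/2}\,d\xi\,du\,dv .
\]
The coefficient of $\tau^k$ is $c_k\int|\nabla^kV|^2dx$, with $c_k=\frac{(-1)^k}{2^{k+1}k!}\iint D^k\,du\,dv\neq0$.
\end{proof}

For $f\in C_0^\infty(\R)$ let $G(s)=\int_{\R^n}f(|\xi|^2+s)\,d\xi$. The Helffer--Robert trace formula takes the form
\begin{equation}\label{e:hr}
\Tr f(P)\sim(2\pi h)^{-n}\sum_{k\ge0}(-2h^2)^k\,a_k(G^{(k)};V),\qquad h\to0.
\end{equation}
We recall why the coefficients are the ones defined above. By Agmon estimates \cite[Chapter 6]{ds}, replacing $V$ by $|x|^2$ far from the origin changes the left side by $\Oh(h^\infty)$, and it does not change the right side. For the modified potential, the calculus of \cite{hr} gives a complete expansion of $\Tr f(P)$ in powers of $h$ for every Schwartz function $f$. Its coefficients are tempered distributions in $f$ supported in a half line. For $f=e_t$ on that half line, \eqref{e:hr} follows from \eqref{e:fk} by Taylor's formula and dominated convergence. Injectivity of the Laplace transform then gives \eqref{e:hr} for all $f$.

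The map $f\mapsto G$ is an Abel integral, and its square is $\pi^n$ times $n$-fold integration from $+\infty$. So it is a bijection of the smooth functions which vanish for large $s$. Moreover the values of $f$ below $\inf V$ play no role in \eqref{e:hr}. Finally, $\Tr f(P)$ involves only $\Oh(h^{-n})$ eigenvalues. Consequently, if $V$ and $V_0$ tend to infinity and their spectra agree up to $o(h^{2k})$, then
\begin{equation}\label{e:equal}
a_j(F;V)=a_j(F;V_0),\qquad 0\le j\le k .
\end{equation}
By approximation this holds for all $F\in C^{2k}$ which vanish for large $s$. By \eqref{e:scale} it persists when both potentials are dilated. The cases $j=0$ and $j=1$ say that
\begin{equation}\label{e:first}
\vol\{V<\Lambda\}=\vol\{V_0<\Lambda\},\qquad\int_{\{V<\Lambda\}}|\nabla V|^2dx=\int_{\{V_0<\Lambda\}}|\nabla V_0|^2dx
\end{equation}
for all $\Lambda$.

\section{Proof of Theorems}

We use two estimates, whose proofs are postponed to \S\ref{s:higher} and \S\ref{s:plane}. The first bounds derivatives of $V$ in terms of a modulus of continuity.

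\begin{prop}\label{p:higher}
Let $k\ge2$, $\alpha\in(0,1]$, $L>0$ and $s_0\in\{-1,\frac12\}$. There are a constant $C$ and a function $F\in C^{2k}(\R)$, with $F=0$ on $[3,\infty)$ and $F''=0$ on $(-\infty,s_0]$, which have the following property. If $V\ge0$ is smooth, tends to infinity, and satisfies
\begin{equation}\label{e:holder}
|V(x)-V(y)|\le(|x-y|/L)^\alpha\quad\text{whenever }V(x)\le3\text{ and }|x-y|\le L,
\end{equation}
then
\begin{equation}\label{e:higher}
\int_{\{s_0+1/4\le V\le11/4\}}|\nabla^kV|^2dx\le C\big(|a_k(F;V)|+\vol\{V<3\}\big).
\end{equation}
\end{prop}

The second shows that in the plane the spectrum supplies a modulus of continuity.

\begin{prop}\label{p:plane}
There are absolute constants $m\ge1$, $\alpha\in(0,\frac12)$ and $C$ with the following property. Let $V_0\ge0$ be an elliptic symbol on $\R^2$, and let $V$ in the class \eqref{e:class} be isospectral to $V_0$. Put $U=(1+V)^{-1/m}$ and $U_0=(1+V_0)^{-1/m}$. Then
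\[
|U(x)-U(y)|\le C\|\nabla U_0\|_{H^1}|x-y|^\alpha\qquad\text{for all }x,y\in\R^2.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:reg}]
By Lemma \ref{l:law}, $\inf V=0$. For $\Lambda\ge1$ put $V^\Lambda(x)=\Lambda^{-1}V(\Lambda^{1/d}x)$, and define $V_0^\Lambda$ in the same way. These two potentials are isospectral. Uniformly in $\Lambda$,
\begin{equation}\label{e:dilated}
1+V_0^\Lambda\ge c\langle x\rangle^d,\qquad|\D^\beta V_0^\Lambda|\le C_\beta(\Lambda^{-1/d}+|x|)^{d-|\beta|}.
\end{equation}
Since $d\ge2$, the first and second derivatives of $(1+V_0^\Lambda)^{-1/m}$ are bounded by $C\langle x\rangle^{-1-d/m}$, which belongs to $L^2(\R^2)$. By Proposition \ref{p:plane}, the functions $(1+V^\Lambda)^{-1/m}$ are uniformly H\"older continuous. Hence $V^\Lambda$ satisfies \eqref{e:holder}, with $L$ depending only on $V_0$. Also $V\to\infty$, because $(1+V)^{-1/m}$ is uniformly continuous and the sublevel sets of $V$ have finite volume. In particular \eqref{e:equal} holds for every $k$.

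On the set $\{\frac12<V_0^\Lambda<3\}$, \eqref{e:dilated} shows that $\Lambda^{-1/d}+|x|$ is bounded above and below, so all derivatives of $V_0^\Lambda$ are bounded there uniformly in $\Lambda$. Take $s_0=\frac12$ in Proposition \ref{p:higher}. By \eqref{e:form}, \eqref{e:equal} and \eqref{e:first},
\[
\int_{\{3/4\le V^\Lambda\le11/4\}}|\nabla^kV^\Lambda|^2dx\le C_k\qquad\text{for all }k\ge2.
\]
If $V^\Lambda(x)=1$, then by \eqref{e:holder} the region of integration contains the ball of radius $4^{-1/\alpha}L$ about $x$. Sobolev embedding gives $|\D^\beta V^\Lambda(x)|\le C_\beta$. This is \eqref{e:symbol} at the points where $V=\Lambda$. At points where $V\le1$, use the same argument with $\Lambda=1$ and $s_0=-1$.

Finally, \eqref{e:symbol} makes $(1+V)^{1/d}$ uniformly Lipschitz. If $V(0)=0$, it follows that $V$ and all its derivatives are uniformly bounded on compact sets. The Arzel\`a--Ascoli theorem gives relative compactness.
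\end{proof}

\begin{proof}[Proof of Theorem \ref{t:poly}]
After adding a constant to both potentials, we may assume $V,V_0\ge0$. By \eqref{e:grad}, $(1+V)^{1-\gamma}$ is Lipschitz. If $V$ did not tend to infinity, it would be bounded by some $\lambda$ on infinitely many disjoint unit balls. Then $E_j(h)\le\lambda+1$ for all $j$ and all small $h$. This is impossible, because by Weyl's law some $E_j^0(h)$ lies in $[\lambda+2,\lambda+3]$. So $V\to\infty$, and \eqref{e:equal} and \eqref{e:first} hold.

For $\Lambda\ge1$ let $R=\Lambda^{1-\gamma}\le\Lambda^{1/d}$. This time put $V^\Lambda(x)=\Lambda^{-1}V(Rx)$, and define $V_0^\Lambda$ likewise. Then $|\nabla V^\Lambda|\le C(1+V^\Lambda)^\gamma$, so \eqref{e:holder} holds with $\alpha=1$ and with $L$ independent of $\Lambda$. The set $\{V_0^\Lambda<3\}$ has volume at most $C\Lambda^{n/d}R^{-n}$, and on it
\[
|\D^\beta V_0^\Lambda|\le C_\beta(R\Lambda^{-1/d})^{|\beta|}\le C_\beta .
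\]
Proposition \ref{p:higher} with $s_0=-1$ therefore gives
\[
\int_{\{V\le\Lambda\}}|\nabla^kV|^2dx=\Lambda^2R^{n-2k}\int_{\{V^\Lambda\le1\}}|\nabla^kV^\Lambda|^2dx\le C\Lambda^{2+n/d-2k(1-\gamma)} .
\]
The exponent is negative. Letting $\Lambda\to\infty$, we find that $\nabla^kV=0$. So $V$ is a polynomial, of some degree $d'$.

For large $\Lambda$, \eqref{e:first} shows that $\vol\{V<\Lambda\}$ is comparable to $\Lambda^{n/d}$. Since $V\le C\langle x\rangle^{d'}$, this gives $d'\ge d$. For the reverse inequality, choose a direction in which the top degree part of $V$ is nonzero. On every line in that direction, $V$ is a polynomial of degree $d'$ with the same leading coefficient. Factoring it shows that the line meets $\{V<\Lambda\}$ in a set of length at most $l=C\Lambda^{1/d'}$. If the line meets $\{V<\Lambda/2\}$, then $V$ rises from $\Lambda/2$ to $\Lambda$ within this set, and the integral of $|\nabla V|^2$ over the set is at least $\Lambda^2/(4l)$. Integrating over all these lines and using \eqref{e:first}, we obtain
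\[
\frac{\Lambda^2}{4l^2}\vol\{V<\Lambda/2\}\le\int_{\{V<\Lambda\}}|\nabla V|^2dx\le C\Lambda^{2-2/d+n/d}.
\]
Hence $d'\le d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:osc}]
By Theorem \ref{t:reg}, (a) implies (c) with $\gamma=\frac12$. In case (c) we may assume $\gamma\ge\frac12$, and Theorem \ref{t:poly} shows that $V$ is a quadratic polynomial tending to infinity. After an isometry, $V=c+\sum\nu_j^2x_j^2$ with $0<\nu_1\le\dots\le\nu_n$. Its eigenvalues are $c+h\sum\nu_j(2p_j+1)$, where $p\in\mathbb Z_{\ge0}^n$. Thus $c=0$, and the multisets $\{\nu\cdot p\}$ and $\{\omega\cdot p\}$ coincide. Now $\nu_{j+1}$ is the smallest element which remains after the numbers $\sum_{i\le j}\nu_ip_i$ are removed with multiplicity. By induction $\nu=\omega$.

In case (b), we have
\[
E_0(h)=h\sum_j\omega_j,\qquad E_j(h)=E_0(h)+2h\omega_j\quad(1\le j\le n).
\]
Fix $h\in(0,h_0)$, and let $\psi>0$ be the normalized ground state of $P$. It decays exponentially, since the spectrum is discrete. For every $h'$ we have $E_0(h')\le h'^2\|\nabla\psi\|^2+\int V\psi^2$, with equality at $h'=h$. Comparing derivatives at $h'=h$ gives
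\begin{equation}\label{e:kinetic}
\|\nabla\psi\|^2=\frac1{2h}\sum_j\omega_j .
\end{equation}

Choose Euclidean coordinates in which the probability measure $\psi^2dx$ is centered and has diagonal covariance, with entries $\sigma_1^2\ge\dots\ge\sigma_n^2$. If $\phi$ is an affine function of $x_1,\dots,x_j$, then
\[
\langle(P-E_0)\phi\psi,\phi\psi\rangle=h^2|\nabla\phi|^2\le h^2\sigma_j^{-2}\|\phi\psi\|^2 .
\]
These functions $\phi\psi$ form a space of dimension $j+1$, so $2h\omega_j\le h^2\sigma_j^{-2}$ by the min-max principle. On the other hand $\frac12=-\int x_j\psi\,\D_j\psi\le\sigma_j\|\D_j\psi\|$. Therefore
\[
\|\D_j\psi\|^2\ge\frac1{4\sigma_j^2}\ge\frac{\omega_j}{2h}.
\]
By \eqref{e:kinetic}, equality holds throughout for every $j$. Hence $\D_j\psi=-h^{-1}\omega_jx_j\psi$, and $V=E_0+h^2\Delta\psi/\psi=\sum\omega_j^2x_j^2$.
\end{proof}

\begin{proof}[Proof of Corollary]
The first statement follows from Theorems \ref{t:reg} and \ref{t:poly}. For the second, write $V=V_4+V_3+V_2+V_1+c$, with $V_j$ homogeneous of degree $j$. Let $W_\eps(x)=\eps^4V(x/\eps)$. By \eqref{e:first}, the functions
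\[
Z_0(\eps)=\int e^{-W_\eps}dx,\qquad Z_1(\eps)=\int|\nabla W_\eps|^2e^{-W_\eps}dx
\]
are the same for $V$ as for $V_0$. In polar coordinates $V_4=r^4g(\theta)$ with $g\ge0$. By Fatou's lemma $\int e^{-V_4}dx=\frac{\sqrt\pi}4\int g^{-1/2}d\theta$ is finite, so $g>0$. Thus $Z_0$ and $Z_1$ are smooth at $\eps=0$, and $Z_1(0)=\frac14\int(16+g'^2/g^2)\,d\theta$. Comparison with $V_0$ shows that $g$ is constant, and then that $g=1$.

After a translation, $V_3$ is harmonic. Write $V_2=\kappa r^2+q$ with $q$ harmonic, and let $Ar^6$ and $Br^4$ be the angular means of $V_3^2$ and $q^2$. Integration by parts gives $Z_1=\int(16r^2+4\kappa\eps^2)e^{-W_\eps}dx$. The means of $r^2,r^4,r^6,r^8$ with respect to the normalized measure $e^{-r^4}dx/Z_0(0)$ are $\pi^{-1/2},\frac12,\pi^{-1/2},\frac34$. So the coefficients of $\eps^2$ in $Z_0/Z_0(0)$ and $Z_1/Z_0(0)$ are
\[
\pi^{-1/2}(A/2-\kappa)\qquad\text{and}\qquad6A-4\kappa .
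\]
They determine $A$ and $\kappa$, and in particular $V_3=0$. Up to terms depending only on $\kappa$, the coefficients of $\eps^4$ are then $B/4-c$ and $16\pi^{-1/2}(B/2-c)$. They determine $B$ and $c$. After a rotation, therefore, $V=V_0+V_1$. Since $V_0$ is even, the value of $Z_0(1)$ gives $\int e^{-V_0}\cosh V_1\,dx=\int e^{-V_0}dx$. Hence $V_1=0$.
\end{proof}

\section{Analysis of the higher invariants}\label{s:higher}

Here we prove Proposition \ref{p:higher}. Fix an integer $N\ge2k/\alpha$. Let $F$ vanish on $[3,\infty)$ and satisfy $F''(s)=\big((s-s_0)(3-s)\big)_+^N$. On the bounded open set $\Omega=\{s_0<V<3\}$, let $\delta(x)\in(0,2]$ be the distance from $V(x)$ to $\{s_0,3\}$. Then on $\Omega$,
\[
F''(V)\ge c\,\delta^N,\qquad|F^{(j)}(V)|\le C\delta^{N+2-j}\quad(2\le j\le2k).
\]

Let $\eps\in(0,\frac14]$. For $x\in\Omega$, let $B_x$ be the ball about $x$ of radius $\rho(x)=L(\eps\delta(x))^{1/\alpha}$. By \eqref{e:holder}, $|V-V(x)|\le\eps\delta(x)$ on $B_x$. Hence $B_x\subset\Omega$, and $\frac34\delta(x)\le\delta\le\frac54\delta(x)$ on $B_x$. It follows that for $y\in\Omega$, the set $\{x\in\Omega:y\in B_x\}$ lies between two balls about $y$ with radii comparable to $\rho(y)$. By Fubini's theorem, for every $g\ge0$,
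\begin{equation}\label{e:average}
C^{-1}\int_\Omega g\le\int_\Omega\rho(x)^{-n}\Big(\int_{B_x}g\Big)dx\le C\int_\Omega g,
\end{equation}
where $C$ depends only on $n$ and $\alpha$.

We use the Gagliardo--Nirenberg inequality \cite{ni} on a ball $B$ of radius $\rho$. It states that if $|v|\le\theta$ on $B$ and $1\le i\le k$, then
\[
\|\nabla^iv\|_{L^{2k/i}(B)}\le C\theta^{1-i/k}\big(\|\nabla^kv\|_{L^2(B)}+\rho^{n/2-k}\theta\big)^{i/k}.
\]
Apply it on $B_x$ with $v=V-V(x)$ and $\theta=\eps\delta(x)$. The orders of the $j$ factors in each term of $Q_{k,j}$ add up to $2k$, so H\"older's inequality gives
\[
\int_{B_x}|Q_{k,j}|\le C\theta^{j-2}\Big(\int_{B_x}|\nabla^kV|^2+\rho(x)^{n-2k}\theta^2\Big).
\]
For $j\ge3$, since $N\ge2k/\alpha$, we conclude that
\[
\int_{B_x}|F^{(j)}(V)Q_{k,j}|\le C\eps\int_{B_x}\delta^N|\nabla^kV|^2+C_\eps\rho(x)^n ,
\]
with $C$ independent of $\eps$. Combining this with \eqref{e:average} and \eqref{e:form}, we obtain
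\[
\int_\Omega\delta^N|\nabla^kV|^2\le C|a_k(F;V)|+C\eps\int_\Omega\delta^N|\nabla^kV|^2+C_\eps\vol\Omega .
\]
The left side is finite because $V$ is smooth and $\Omega$ is bounded. Choosing $C\eps\le\frac12$ proves \eqref{e:higher}.

\section{Analysis of the heat trace in the plane}\label{s:plane}

Here we prove Proposition \ref{p:plane}. For $m\ge1$ and a positive continuous function $g$ on $[0,1]$, let
\[
J(g)=\frac1{m+2}\left[\int_0^1g^2-\Big(\int_0^1g^{-m}\Big)^{-2/m}\right],\qquad\Var g=\int_0^1g^2-\Big(\int_0^1g\Big)^2 .
\]
By Jensen's inequality $J\ge0$. For a positive smooth function $U$ on $\R^2$ and $\tau>0$, define
\[
I(\tau;U)=\int_{\R^2}\E\,J(g_x)\,dx,\qquad g_x(u)=U(x+\sqrt\tau\,b_u).
\]

If $U=(1+V)^{-1/m}$, then $(m+2)J(g_x)$ is the defect in Jensen's inequality for the function
\[
(1+s)^{-2/m}=\frac1{\Gamma(2/m)}\int_0^\infty t^{2/m-1}e^{-t}e_t(s)\,dt,
\]
applied to $V$ along the loop $x+\sqrt\tau\,b$. The defect for each $e_t$ is nonnegative, so Tonelli's theorem gives
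\[
I(\tau;U)=\frac1{(m+2)\Gamma(2/m)}\int_0^\infty t^{2/m-1}e^{-t}\big(M_0(e_t;V)-M_\tau(e_t;V)\big)dt .
\]
Under the hypotheses of Proposition \ref{p:plane}, Lemma \ref{l:law} therefore shows that
\begin{equation}\label{e:sameI}
I(\tau;U)=I(\tau;U_0)\qquad\text{for all }\tau>0 .
\end{equation}

We will show that $I(\tau;U)/\tau$ measures the part of the Dirichlet energy of $U$ at frequencies below $\tau^{-1/2}$, up to manageable errors. The first step compares $J$ with the variance. The factor $1/m$ in the next lemma is what controls narrow peaks of $V$.

\begin{lem}\label{l:point}
There are a constant $C_m$ and a cubic form $T$, with $|T(\ell)|\le C_m\|\ell\|_\infty^3$, such that the following holds. If $g=a+\ell+r$ is positive on $[0,1]$, where $a>0$ is a constant and $\ell,r$ are continuous, then
\begin{equation}\label{e:point}
\Big|J(g)-\Var g-\frac{T(\ell)}a\Big|\le\frac{80}m\|r\|_\infty^2+C_m\Big(\|r\|_2^2+\frac{\|\ell\|_\infty^4}{a^2}\Big).
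\end{equation}
\end{lem}

\begin{proof}
By homogeneity we may take $a=1$. For $\|v\|_\infty\le\frac12$, expand $\theta\mapsto J(1+\theta v)$ by Taylor's formula and bound the fourth derivative by H\"older's inequality. This gives
\begin{equation}\label{e:taylor}
J(1+v)=\Var v+T(v)+\Oh_m\Big(\int_0^1v^4\Big),
\end{equation}
where $T(v)$ is a linear combination of $\int v^3$, $\int v\int v^2$ and $(\int v)^3$. We distinguish three cases.

Suppose $\|\ell\|_\infty\le\frac14$ and $\|r\|_\infty\le\frac14$. Take $v=\ell+r$ in \eqref{e:taylor}. Then $\int v^4\le8(\|\ell\|_\infty^4+\|r\|_2^2)$, and
\[
|T(v)-T(\ell)|\le C_m\big(\|\ell\|_\infty^2\|r\|_2+\|r\|_2^2\big).
\]
This proves \eqref{e:point}.

Suppose $\|\ell\|_\infty>\frac14$. Both $J(g)$ and $\Var g$ lie between $0$ and $\int g^2\le3(1+\|\ell\|_\infty^2+\|r\|_2^2)$. So each of the three terms on the left of \eqref{e:point} is bounded by $C_m(\|\ell\|_\infty^4+\|r\|_2^2)$.

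Suppose finally $\|\ell\|_\infty\le\frac14<\|r\|_\infty$. Then $0\le J(g)\le\frac1m\int g^2\le\frac4m+2\|r\|_2^2$, and
\[
\Var g+|T(\ell)|\le2\|r\|_2^2+C_m\|\ell\|_\infty^2\le2\|r\|_2^2+\frac1m+C_m'\|\ell\|_\infty^4 .
\]
Since $\frac5m\le\frac{80}m\|r\|_\infty^2$, this again proves \eqref{e:point}.
\end{proof}

To integrate the term $\|r\|_\infty^2$ we need a standard maximal inequality. We include its proof, which uses the decomposition of Lyons and Zheng \cite{lz}.

\begin{lem}\label{l:max}
There is an absolute constant $C$ such that for $f\in C^\infty\cap H^1(\R^2)$ and $\tau>0$,
\[
\int\E\sup_{0\le u\le1}|f(x+\sqrt\tau\,b_u)|^2dx\le C\big(\|f\|_2^2+\tau\|\nabla f\|_2^2\big).
\]
\end{lem}

\begin{proof}
By scaling and Fatou's lemma we may assume $\tau=1$ and $f\in C_0^\infty$. The bridge is invariant under $u\mapsto1-u$, and on $[0,\frac12]$ its law has density at most $2$ with respect to that of a Brownian motion $\mathcal B$. So it suffices to treat $X_u=x+\mathcal B_u$ on $[0,\frac12]$.

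When $x$ is distributed according to Lebesgue measure, $X$ has the same law as its time reversal $X'_u=X_{1/2-u}$. Let $N_u=\int_0^u\nabla f(X)\cdot dX$, and let $N'$ be the same functional of $X'$. Apply It\^o's formula to $X$ and to $X'$, and subtract. The terms containing $\Delta f$ cancel, leaving
\[
2\big(f(X_u)-f(X_0)\big)=N_u-\big(N'_{1/2}-N'_{1/2-u}\big).
\]
Doob's inequality gives $\int\E\sup_uN_u^2\,dx\le2\|\nabla f\|_2^2$, and the same holds for $N'$.
\end{proof}

Given $U$ with $\nabla U\in L^2$, we use the notation
\[
d\mu=(2\pi)^{-2}|\widehat{\nabla U}(\xi)|^2d\xi,\qquad y=\tau|\xi|^2,\qquad w(y)=\min(y,1/y),
\]
\[
\nu(y)=\frac1y\iint\big(1-e^{-yD(u,v)/2}\big)\,du\,dv .
\]
Thus $\mu(\R^2)=\|\nabla U\|_2^2$, and
\begin{equation}\label{e:nu}
\max\Big(0,\frac1{12}-Cy\Big)\le\nu(y)\le\min\Big(\frac1{12},\frac1y\Big).
\end{equation}

\begin{lem}\label{l:energy}
There is an absolute constant $C_1$ such that, for every bounded positive smooth $U$ on $\R^2$ with $\nabla U\in L^2$ and every $\tau>0$,
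\begin{equation}\label{e:energy}
\Big|\frac{I(\tau;U)}\tau-\int\nu(y)\,d\mu\Big|\le\frac{C_1}m\int\min(y,1)^2d\mu+C_m\int w(y)\,d\mu .
\end{equation}
\end{lem}

\begin{proof}
Let $S=e^{\tau\Delta}U$, which is positive and has bounded derivatives. Apply Lemma \ref{l:point} to $g_x$, with
\begin{gather*}
a=S(x),\qquad\ell(u)=\sqrt\tau\,\nabla S(x)\cdot b_u,\qquad r=r_1+r_2,\\
r_1(u)=(U-S)(x+\sqrt\tau\,b_u),\qquad r_2(u)=S(x+\sqrt\tau\,b_u)-a-\ell(u).
\end{gather*}
For each $x$ we have $\E\,T(\ell)=0$, because $b$ and $-b$ have the same law. Since $\Var g=\frac12\iint(g(u)-g(v))^2du\,dv$, Plancherel's theorem gives
\[
\int\E\Var g_x\,dx=\tau\int\nu(y)\,d\mu .
\]
It remains to integrate the right side of \eqref{e:point}. All constants in the rest of the proof are absolute.

For $r_1$, Plancherel's theorem gives
\[
\int\E\|r_1\|_2^2\,dx=\|U-S\|_2^2=\tau\int\frac{(1-e^{-y})^2}y\,d\mu\le\tau\int w\,d\mu .
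\]
Also $\|\nabla(U-S)\|_2^2\le\int\min(y,1)^2d\mu$. So Lemma \ref{l:max} gives
\[
\int\E\|r_1\|_\infty^2\,dx\le C\tau\int\big(w+\min(y,1)^2\big)\,d\mu .
\]

For $r_2$, Taylor's formula bounds $\|r_2\|_\infty$ by $\tau\|b\|_\infty^2$ times the supremum of $|\nabla^2S|$ on the ball of radius $\sqrt\tau\|b\|_\infty$ about $x$. The embedding $H^2\subset L^\infty$ on balls of radius $\sqrt\tau$ gives, for any smooth $f$ and any $\rho>0$,
\[
\int\sup_{|z|\le\sqrt\tau\rho}|f(x+z)|^2dx\le C(1+\rho)^2\sum_{j=0}^2\tau^j\|\nabla^jf\|_2^2 .
\]
Therefore
\[
\int\E\|r_2\|_\infty^2\,dx\le C\tau\int(y+y^2+y^3)e^{-2y}d\mu\le C\tau\int w\,d\mu .
\]

For $\ell$ we use an inequality of Lions and Villani \cite{lv}. Let $f=S+\eps$ with $\eps>0$. Then $(\D_if)^3/f\in W^{1,1}$, and integrating its derivative gives
\[
\int\frac{(\D_if)^4}{f^2}=3\int\frac{(\D_if)^2}f\,\D_i^2f,\qquad\text{hence}\qquad\int\frac{(\D_if)^4}{f^2}\le9\|\D_i^2f\|_2^2 .
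\]
Letting $\eps\to0$, we obtain
\[
\int\E\,\frac{\|\ell\|_\infty^4}{a^2}\,dx\le C\tau^2\int\frac{|\nabla S|^4}{S^2}\le C\tau^2\|\nabla^2S\|_2^2\le C\tau\int w\,d\mu .
\]
The multiplier $\min(y,1)^2$ arose only from $\|r_1\|_\infty^2$, which enters \eqref{e:point} with a factor $\Oh(1/m)$. This proves \eqref{e:energy}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:plane}]
Fix $m\ge\max(1,24C_1)$. From now on the constants $C_m$ are absolute. We may assume $\nabla U_0\in H^1$. Let $\mu_0$ be the measure associated with $U_0$. By \eqref{e:sameI}, \eqref{e:nu} and Lemma \ref{l:energy} applied to $U_0$,
\begin{equation}\label{e:data}
\Big|\frac{I(\tau;U)}\tau-\frac{\mu_0(\R^2)}{12}\Big|\le C\int\min(y,1)\,d\mu_0 .
\end{equation}
The right side tends to $0$ as $\tau\to0$.

By \eqref{e:taylor}, $J(g_x)/\tau\to\Var(\nabla U(x)\cdot b)$ as $\tau\to0$, for each $x$ and $b$. This limit has expectation $|\nabla U(x)|^2/12$. Since $J\ge0$, Fatou's lemma and \eqref{e:data} show that $\nabla U\in L^2$ and
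\[
\mu(\R^2)\le\mu_0(\R^2).
\]
We may therefore apply Lemma \ref{l:energy} to $U$. Together with \eqref{e:data}, it gives
\[
\int\Big(\frac1{12}-\nu(y)-\frac1{24}\min(y,1)^2\Big)d\mu\le C\int w\,d\mu+C\int\min(y,1)\,d\mu_0 .
\]
By \eqref{e:nu}, the integrand on the left is at least $\frac1{24}-w$ for $y\ge1$, and at least $-w$ for $y<1$. Hence there is an absolute constant $C_2\ge1$ such that, for all $\tau>0$,
\begin{equation}\label{e:hole}
\mu\{\tau|\xi|^2\ge1\}\le C_2\int w(\tau|\xi|^2)\,d\mu+C_2\int\min(\tau|\xi|^2,1)\,d\mu_0 .
\end{equation}

Let $\alpha=1/(6C_2)$. For $\eps>0$ put $X_\eps=\int\min(|\xi|^2,\eps^{-1})^\alpha d\mu$, which is finite. Integrate \eqref{e:hole} over $\tau\in(\eps,\infty)$ against $\tau^{-1-\alpha}d\tau$. The left side gives exactly $X_\eps/\alpha$. For the first term on the right we use
\[
\int_\eps^\infty w(\tau|\xi|^2)\tau^{-1-\alpha}d\tau\le3\min(|\xi|^2,\eps^{-1})^\alpha .
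\]
When $|\xi|^2\le\eps^{-1}$ this follows from $\int_0^\infty w(y)y^{-1-\alpha}dy=2/(1-\alpha^2)$, and otherwise it follows from $w(y)\le1/y$. We obtain
\[
6C_2X_\eps\le3C_2X_\eps+C\int|\xi|^{2\alpha}d\mu_0 .
\]
Absorb the first term on the right and let $\eps\to0$. Together with $\mu(\R^2)\le\mu_0(\R^2)$, this gives
\[
\|\nabla U\|_{H^\alpha}\le C\|\nabla U_0\|_{H^1}.
\]
In the plane $H^\alpha\subset L^{2/(1-\alpha)}$. By Morrey's inequality, $U$ is H\"older continuous with exponent $\alpha$ and with the stated bound.
\end{proof}

\end{document}
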